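\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\iu}{\mathrm i}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Parabolic two-scale reduction: the heat equation\\ from a fixed deterministic lattice dynamics}
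\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the heat equation from an oscillator lattice whose law of motion is deterministic, conserves energy, and does not depend on the scaling parameter. The model is a harmonic Klein--Gordon lattice with gyroscopic forces driven by expanding circle maps. Canestrari, Liverani and Olla obtained the heat equation for its mean energy when the forcing becomes infinitely fast as the system grows. They left open both the case of a fixed forcing and the law of large numbers.

The first part of the paper develops a reduction method that needs no small parameter. It combines an embedding of the covariance dynamics, an exact Bloch transformation, and a spectral analysis in which all slow modes other than the energy are excluded by a scattering argument.

The second part applies the method to the atomic chain and to its analogues in higher dimensions. For every non-constant forcing, of any speed and strength, the energy diffuses with a finite and positive coefficient. The limit holds in the mean for all finite-energy data, and in probability for all data that do not concentrate on single atoms.
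\end{abstract}

\section{Introduction}

An important goal in the theory of micro-macro transitions is to obtain the equations of thermodynamics from the motion of atoms. Giannoulis, Herrmann and Mielke \cite{GHM08} organize such transitions for lattices in three steps: an embedding, an exact two-scale transformation, and a reduction. They stress that every reduced model needs a separate justification. Their reduced models describe coherent waves and are again Hamiltonian.

Heat conduction is of a different nature. It concerns the energy stored in incoherent oscillations, and its macroscopic law is irreversible. Deriving it from a deterministic dynamics is a classical problem \cite{BLR00}. In a harmonic lattice the energy moves ballistically \cite{DPST86,Mie06}. Diffusion has been proved when a conservative noise is added, see \cite{BO05,Sim13,Luk14}. For deterministic systems there are perturbative results on random walks and coupled maps driven by chaotic variables \cite{DL08,BK13}.

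The closest work is that of Canestrari, Liverani and Olla \cite{CLO}. They replace the noise by a chaotic force that acts like a magnetic field and is updated at time intervals $\delta$. On a ring of $L$ atoms they derive the heat equation for the mean energy, provided that $\delta\le L^{-a}$ with $a>6$. In this regime the force tends to white noise. They name the limit $L\to\infty$ at small but \emph{fixed} $\delta$ as the final objective, and describe it as an extremely hard problem. They also point out that a law of large numbers is missing. We solve both problems on the infinite lattice, for every $\delta>0$ and in every dimension.

\subsection{Motivating examples}

The first example is the model of \cite{CLO}. Each site $j\in\Z^d$ carries a planar displacement $x_j\in\C\cong\R^2$ and a phase $\phi_j$ in the circle $T^1$. The law of motion reads
\begin{equation}\label{KG}
\ddot x_j=\alpha(\triangle x)_j-v\,x_j+\iu\,b\big(f^{\lfloor t/\delta\rfloor}(\phi_j)\big)\,\dot x_j ,
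\end{equation}
where $\triangle$ is the discrete Laplacian and $\alpha,v>0$. The last term rotates the velocity and does no work. Hence the sum $\mathcal H$ of the local energies
\[
e_j=\tfrac12|\dot x_j|^2+\tfrac v2|x_j|^2+\tfrac\alpha4\sum_{|l-j|=1}|x_l-x_j|^2
\]
is conserved.

\begin{assumption}\label{A1}
The time $\delta>0$ is arbitrary, $f:T^1\to T^1$ is a $C^2$ map with $f'>1$, and $b:T^1\to\R$ is Lipschitz and not constant.
\end{assumption}

Let $\mu$ be the absolutely continuous invariant probability measure of $f$. We draw the initial phases $\phi=(\phi_j)$ from $\mu^{\otimes\Z^d}$ and write $\E$ for the expectation. Nothing else is random.

The second example is the Schr\"odinger lattice
\begin{equation}\label{Sch}
-\iu\dot A_j=(\triangle A)_j+b\big(f^{\lfloor t/\delta\rfloor}(\phi_j)\big)A_j .
\end{equation}
It is a time-dependent Hamiltonian system, and its phase symmetry yields the integral of motion $\sum_j|A_j|^2$. Diffusion is known when the potential is generated by a Markov process with an $L^2$ spectral gap, see Pillet \cite{Pil85} and Kang and Schenker \cite{KS09}. A deterministic forcing has no such gap.

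\subsection{Main result for the atomic chain}

The macroscopic variables are $\tau=\eps^2t$ and $y=\eps j$. Since \eqref{KG} is linear, we normalize the total energy to be of order one. A \emph{local observable} $Q$ is a Hermitian form in finitely many of the variables $x_l,\dot x_l$. Its translate to the site $j$ is $Q_j$. Its mean in the Gibbs state of the unforced lattice with unit energy per site is $\overline Q$.

\begin{theorem}\label{Main}
Under Assumption \ref{A1} there are $D,C\in(0,\infty)$ such that \eqref{KG} has the following properties.
\begin{enumerate}
\item For all initial data of finite energy, all $p\in\R^d$ and all $t\ge0$,
\[
\Big|\,\E\sum_j\e^{\iu p\cdot j}e_j(t)-\e^{-D|p|^2t}\sum_j\e^{\iu p\cdot j}e_j(0)\Big|\le C\,|p|\,\mathcal H .
\]
\item Consider initial data depending on $\eps$ such that $\sup_je_j(0)\to0$, and such that the measures with masses $e_j(0)$ at the points $\eps j$ converge weakly to a finite measure $E_0$. Let $E$ solve
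\[
\partial_\tau E=D\,\Delta_yE,\qquad E(0)=E_0 .
\]
Then, for every $\tau>0$, every $g\in C_0(\R^d)$ and every local observable $Q$,
\[
\sum_jg(\eps j)\,Q_j(\tau/\eps^2)\;\longrightarrow\;\overline Q\int_{\R^d}g(y)E(\tau,y)\,\d y
\qquad\text{in }L^2(\mu^{\otimes\Z^d}).
\]
\end{enumerate}
\end{theorem}

With $Q_j=e_j$, the second statement says that \emph{individual trajectories} follow the heat equation for most choices of the initial phases. For general $Q$ it also gives equipartition. The condition on $b$ is sharp, because a constant $b$ leads to ballistic transport. In contrast to \cite{CLO}, $b$ need not have mean zero and may be a coboundary. On the other hand, \cite{CLO} works on a ring and admits non-invariant product densities for the phases, which we do not treat. The lattice is harmonic and does not act back on the phases, so Fourier's law for closed anharmonic Hamiltonian lattices is not settled here.

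\subsection{General approach to parabolic two-scale reduction}

We follow the three steps of \cite{GHM08}, but apply them to covariances. The \textbf{embedding} regards the covariance as a function of the current phases. This gives a closed linear evolution. The \textbf{transformation} is a Bloch decomposition, which turns the slow space variable into a small wave vector $p$. Both steps are modelled on \cite{Pil85,KS09}.

The \textbf{reduction} uses the spectral method for limit theorems \cite{GH88} and contains the main work. We first show that only finitely many modes can be slow. This is delicate, because there are infinitely many phases and the two indices of the covariance can be far apart. A slow mode then solves an exact cohomological equation. In the spirit of Liv\v{s}ic \cite{Liv72}, we evaluate this equation on a special orbit, along which the lattice is homogeneous except for a transient impurity. The impurity scatters each plane wave into almost all others, so only the energy survives. Finally, a reversed martingale yields the law of large numbers.

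The abstract theory is developed in \S\ref{Gen} and applied in \S\ref{Chain}.

\section{Parabolic two-scale reduction}\label{Gen}

\subsection{Unitary lattices with chaotic forcing}

On $\ell^2(\Z^d;\C^N)$ we consider
\begin{equation}\label{Abs}
\dot\psi=\iu\Big(H+\sum_jb\big(f^{\lfloor t/\delta\rfloor}(\phi_j)\big)P_j\Big)\psi,\qquad\psi(0)=\psi^0 .
\end{equation}
Here $u\in\C^N$ is a unit vector, $u_j$ is its copy at the site $j$, and $P_j=u_ju_j^*$. The position operator is $X$. A convolution operator with kernel $K(j,l)=K_{l-j}$ has the symbol $\hat K(\theta)=\sum_rK_r\e^{\iu\theta\cdot r}$, $\theta\in T^d$.

\begin{assumption}\label{A2}
\begin{enumerate}
\item $H$ is a self-adjoint convolution with $|H_r|\le C\e^{-2\kappa_0|r|}$. Its kernel is invariant under permutations and sign changes of the coordinates of $r$.
\item For every $\beta\in\R$ and $\theta\in T^d$, the matrix $\hat H(\theta)+\beta uu^*$ has simple eigenvalues $\nu_1(\theta)<\dots<\nu_N(\theta)$. Its eigenprojections satisfy $E_a(\theta)u\ne0$.
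\item For every $\beta$, the function $\theta\mapsto\nu_a(\theta+p)-\nu_{a'}(\theta)$ is constant only if $a=a'$ and $p=0$ in $T^d$.
\end{enumerate}
\end{assumption}

In this section a local observable is a Hermitian kernel with $|Q(j,l)|\le C\e^{-c(|j|+|l|)}$, and $Q_j$ is again its translate.

\begin{theorem}\label{AbsThm}
Under Assumptions \ref{A1} and \ref{A2} there are $D,c,C>0$ and a function $\omega$ with $\omega(0+)=0$ such that the following holds for $\|\psi^0\|\le1$, $p\in\R^d$ and $t\ge0$. Set $h(p,t)=\e^{-D|p|^2t}\langle\psi^0,\e^{\iu p\cdot X}\psi^0\rangle$.
\begin{enumerate}
\item $\big|\E\langle\psi(t),\e^{\iu p\cdot X}\psi(t)\rangle-h(p,t)\big|\le C|p|$.
\item For every local observable $Q$,
\[
\Big|\E\sum_j\e^{\iu p\cdot j}\langle\psi(t),Q_j\psi(t)\rangle-\tfrac1N(\Tr Q)\,h(p,t)\Big|\le C_Q(|p|+\e^{-ct}).
\]
\item $\Var\langle\psi(t),\Phi\psi(t)\rangle\le\|\Phi\|^2\,\omega(\|\psi^0\|_{\ell^\infty})$ for every bounded self-adjoint operator $\Phi$.
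\end{enumerate}
\end{theorem}

Let $V(t)=V(t;\phi)$ be the unitary solution operator of \eqref{Abs}, and put $U=V(\delta)$ and $V_n=V(n\delta)$. With $f$ acting on each coordinate, we have $V_n(\phi)=U(f^{n-1}\phi)\cdots U(\phi)$.

\begin{lemma}\label{Prop}
There is $c_1$ such that, for $0<\kappa\le\kappa_0$ and $0\le t\le n\delta$,
\begin{equation}\label{Vdec}
|V(t)(j,l)|\le\e^{c_1\kappa n}\e^{-\kappa|j-l|}.
\end{equation}
Replacing one phase $\phi_s$ by $\phi_s'$ changes $V(t)(j,l)$ by at most
\begin{equation}\label{Vlip}
C_n|\phi_s-\phi'_s|\,\e^{-\kappa_0(|j-s|+|s-l|)}.
\end{equation}
\end{lemma}

\begin{proof}
If $w$ is bounded with Lipschitz constant $\kappa$, Schur's test gives $\|\e^wH\e^{-w}-H\|\le C\kappa$. Moreover, $\e^w$ commutes with all $P_j$. Thus $\|\e^wV(t)\e^{-w}\|\le\e^{C\kappa t}$, which implies \eqref{Vdec}. The same bound holds between any two times, and Duhamel's formula yields \eqref{Vlip}.
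\end{proof}

\subsection{The embedded system}

We recall the standard theory of expanding maps \cite[Ch.~2]{Bal00}. The measure $\mu$ has a positive density. The normalized transfer operator $L$ averages over the preimages of a point and satisfies $(Lg)\circ f=\E[g\,|\,f\phi]$. There is $\vartheta<1$ with $\Lip(L^ng)\le C\vartheta^n\Lip(g)$.

Let $\Theta=(T^1)^{\Z^d}$ carry the product topology, and let $(\sigma_j\phi)_s=\phi_{s+j}$. We denote by $\cL$ the product of the operators $L$ over all sites. Then
\[
(\cL^ng)\circ f^n=\E[g\,|\,f^n\phi],\qquad\cL(g\cdot h\circ f)=h\,\cL g ,
\]
and the coordinates of $\phi$ are conditionally independent given $f^n\phi$.

We fix $\kappa\in(0,\kappa_0/8]$ such that $\vartheta_1:=\vartheta\e^{4c_1\kappa}<1$. For a continuous vector- or matrix-valued function $g$ on $\Theta$, let $\Lip_s(g)$ be its Lipschitz constant in $\phi_s$. For a finite set $S\subset\Z^d$, the Banach space $B_S$ is defined by the norm
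\[
\|g\|_S=|g|_\infty+[g]_S,\qquad[g]_S=\sup_s\e^{\kappa\dist(s,S)}\Lip_s(g).
\]
Its unit ball is compact in $|\cdot|_\infty$ by the Arzel\`a--Ascoli theorem. The bound for $L$ and Lemma \ref{Prop} give
\begin{equation}\label{Basic}
\begin{gathered}
{[\cL^ng]_S}\le C\vartheta^n[g]_S,\qquad\|V_n(0,j)\|_{\{0\}}\le C_n\e^{-\kappa_0|j|/2},\\
\sum_j\e^{\kappa|j|}|V_n(0,j)|_\infty\le C\e^{2c_1\kappa n}.
\end{gathered}
\end{equation}

The embedded state is the conditional covariance $\Gamma_n$, defined by
\[
\Gamma_n(f^n\phi)=\E[\psi(n\delta)\psi(n\delta)^*\,|\,f^n\phi].
\]
It obeys the closed equation $\Gamma_{n+1}=\cL(U\Gamma_nU^*)$.

\subsection{Exact two-scale transformation}

A kernel is called \emph{covariant} if $c(j,l;\phi)=c_{l-j}(\sigma_j\phi)$. Let $\cX$ be the space of covariant kernels with finite norm
\[
\|c\|=|c|+[c],\qquad|c|=\sum_r|c_r|_\infty,\qquad[c]=\sum_r[c_r]_{\{0,r\}}.
\]
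We abbreviate $[c_r]=[c_r]_{\{0,r\}}$. With $U_p=\e^{-\iu p\cdot X}U\e^{\iu p\cdot X}$ we define
\[
\cT_pc=\cL(U_p\,c\,U^*)\quad\text{on }\cX,\qquad
T_\theta g=\cL\Big(\sum_jU_\theta(0,j)\,g\circ\sigma_j\Big)\quad\text{on }B_{\{0\}}.
\]
The first operator propagates covariances, and the second one propagates $\C^N$-valued amplitudes. By \eqref{Basic} both are bounded and depend analytically on $p$ and $\theta$ near $T^d$. Below, $\d p$ is the normalized measure on $T^d$.

\begin{lemma}\label{Trafo}
Let $\psi^0$ be finitely supported, and set $c^p_r=\sum_j\e^{-\iu p\cdot j}\psi^0_j(\psi^0_{j+r})^*$. Then
\begin{gather}
\Gamma_n=\int_{T^d}\e^{\iu p\cdot X}\,\cT_p^nc^p\,\d p,\label{Bloch}\\
\E\sum_j\e^{-\iu p\cdot j}\langle\psi(n\delta),Q_j\psi(n\delta)\rangle=\E\Tr\big(Q\,\e^{\iu p\cdot X}\cT_p^nc^p\big).\label{Mean}
\end{gather}
Moreover, $|c^p_r|\le\|\psi^0\|^2$ and $\int\sum_r|c^p_r|^2\,\d p\le\|\psi^0\|^4$.
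\end{lemma}

\begin{proof}
We have $\e^{\iu p\cdot X}c^p=\sum_s\e^{\iu p\cdot s}\psi^{(s)}(\psi^{(s)})^*$, where $\psi^{(s)}$ is the translate of $\psi^0$ by $s$. In addition, $\cL(U\e^{\iu p\cdot X}cU^*)=\e^{\iu p\cdot X}\cT_pc$. Integration in $p$ gives \eqref{Bloch}, and the translation invariance of $\E$ gives \eqref{Mean}. The bounds follow from the Cauchy--Schwarz inequality and Plancherel's theorem.
\end{proof}

The functional $\cE(c)=\frac1N\E\Tr c_0$ satisfies $\cE(cc')=\cE(c'c)$ by translation invariance. In particular, $\cE\circ\cT_0=\cE$, while $\cT_0\Id=\Id$ and $\cE(\Id)=1$. We write $\|c\|_2^2=\cE(cc^*)$.

\begin{lemma}\label{LY}
For real $p$ and $\theta$,
\begin{gather}
[\cT_p^nc]\le C\vartheta_1^n[c]+C_n|c|,\qquad
[T_\theta^ng]_{\{0\}}\le C\vartheta_1^n[g]_{\{0\}}+C_n|g|_\infty,\label{LYeq}\\
\|c\|_2^2=\|\cT_pc\|_2^2+\|U_pcU^*-(\cT_pc)\circ f\|_2^2 .\label{Pyth}
\end{gather}
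If $\cT_pc=\zeta c$ with $c\neq0$ and $|\zeta|\ge1$, then $|\zeta|=1$ and
\begin{equation}\label{Coh2}
U_p(\phi)c(\phi)U(\phi)^*=\zeta c(f\phi)\quad\text{for all }\phi.
\end{equation}
If $T_\theta g=\zeta g$ with $g\ne0$ and $|\zeta|\ge1$, then $|\zeta|=1$, and the field $\Psi_j=\e^{\iu\theta\cdot j}g\circ\sigma_j$ satisfies
\begin{equation}\label{Coh1}
U(\phi)\Psi(\phi)=\zeta\Psi(f\phi)\quad\text{for all }\phi.
\end{equation}
\end{lemma}

\begin{proof}
The components of the iterates are
\begin{equation}\label{Iter}
(\cT_p^nc)_r=\sum_{j,l}\e^{\iu p\cdot j}\,\cL^n\big(V_n(0,j)\,c(j,l)\,V_n(r,l)^*\big).
\end{equation}
We have $[g]_{\{0,r\}}\le\e^{\kappa(|j|+|l-r|)}[g]_{\{j,l\}}$. The product rule and \eqref{Basic} therefore give the first bound in \eqref{LYeq}. The second bound is the same computation with one factor $V_n$.

Unitarity and the cyclicity of $\cE$ yield $\|U_pcU^*\|_2=\|c\|_2$. Since $\cL$ is a conditional expectation, \eqref{Pyth} follows. For an eigenvector with $|\zeta|\ge1$ it forces $|\zeta|=1$ and \eqref{Coh2} almost everywhere. By continuity and the full support of $\mu$, the identity holds everywhere. For amplitudes, translation invariance gives
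\[
\E|(U\Psi)_0|^2=\E\langle\Psi_0,(U^*U\Psi)_0\rangle=\E|\Psi_0|^2,
\]
and we conclude in the same way.
\end{proof}

\subsection{Reduction principles}

We use the following consequence of Nussbaum's formula \cite{Nus70}, compare \cite{Hen93}. Suppose that a bounded operator $A$ satisfies $\|Az\|\le q\|z\|+K|z|'$, and that the unit ball is totally bounded for the seminorm $|\cdot|'$. Then the essential spectral radius of $A$ is at most $2q$. Outside the corresponding disc, the spectrum consists of isolated eigenvalues of finite multiplicity.

\paragraph{Scattering at a transient impurity}
Let $\gamma_*$ be a fixed point of $f$, and let $\phi_*$ be the configuration with all phases equal to $\gamma_*$. The iterated preimages of $\phi_*$ are dense in $\Theta$. Consequently,
\begin{equation}\label{Uniq}
\text{a continuous solution of \eqref{Coh2} or \eqref{Coh1} that vanishes at $\phi_*$ is zero.}
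\end{equation}
Put $H_*=H+b(\gamma_*)\sum_jP_j$ and $U_*=U(\phi_*)=\e^{\iu\delta H_*}$. From now on, $\nu_a$ and $E_a$ refer to the symbol of $H_*$. They are analytic in $\theta$, and no $\nu_a$ is constant.

Since $b$ is not constant, it differs from $b(\gamma_*)$ at some iterated preimage of $\gamma_*$. We continue this point backwards along the inverse branch that fixes $\gamma_*$. This gives a full orbit $(\gamma_n)_{n\in\Z}$ with $\gamma_n=\gamma_*$ for $n\ge0$ and $\gamma_n\to\gamma_*$ exponentially as $n\to-\infty$. Let $\phi^{(n)}$ equal $\gamma_n$ at the origin and $\gamma_*$ elsewhere. Along this orbit, \eqref{Abs} becomes
\begin{equation}\label{Imp}
\dot\chi=\iu\big(H_*+\beta(t)P_0\big)\chi,\qquad\beta(t)=b(\gamma_{\lfloor t/\delta\rfloor})-b(\gamma_*).
\end{equation}
The function $\beta$ vanishes for $t\geq0$, decays exponentially as $t\to-\infty$, and is non-zero on some interval.

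\begin{lemma}\label{Scat}
Let $\chi_*(t)=\e^{\iu tH_*}(\e^{\iu\theta\cdot j}z)_j$ with $z\in\C^N\setminus\{0\}$. Then \eqref{Imp} has exactly one solution $\chi=\chi_*+w$ with $\|w(t)\|_{\ell^2}\to0$ as $t\to-\infty$. The Fourier transform $\hat w$ of $w(0)$ satisfies $E_a(\theta')\hat w(\theta')\ne0$ for every $a$ and almost every $\theta'$.
\end{lemma}

\begin{proof}
The function $w$ solves \eqref{Imp} with the additional source $\iu\beta P_0\chi_*$, which is integrable in time with values in $\ell^2$. Unitarity gives existence, uniqueness and boundedness of $w$. Set $k(t)=\beta(t)\langle u_0,\chi(t)\rangle$. Duhamel's formula for $H_*$ yields
\[
E_a(\theta')\hat w(\theta')=\iu\,\hat k(\nu_a(\theta'))\,E_a(\theta')u,\qquad\hat k(\nu)=\int_\R\e^{-\iu\nu t}k(t)\,\d t .
\]
Since $k$ decays exponentially, $\hat k$ is analytic on $\R$.

If $k$ vanished, so would $w$, and
\[
\langle u_0,\chi_*(t)\rangle=\sum_a\e^{\iu t\nu_a(\theta)}\langle u,E_a(\theta)z\rangle
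\]
would vanish on an interval. This contradicts Assumption \ref{A2}(2). Hence $\hat k$ has isolated zeros. Their preimage under the non-constant analytic function $\nu_a$ is a null set.
\end{proof}

\paragraph{Decay of the amplitudes}

\begin{lemma}\label{Amp}
There are $\rho<1$ and $\eta>0$ such that
\[
|\cL^n(V_n(0,j)g)|_\infty\le C\rho^n\e^{-\eta|j|}\|g\|_{\{j\}}
\]
for all $n$, $j$ and $g\in B_{\{j\}}$.
\end{lemma}

\begin{proof}
By \eqref{LYeq}, the essential spectral radius of $T_\theta$ is less than one. Suppose that $T_\theta$ has an eigenvalue with $|\zeta|\ge1$, and let $\Psi$ be the field in \eqref{Coh1}. By \eqref{Uniq}, $\Psi(\phi_*)$ is a non-zero plane wave. It generates a free solution $\chi_*$ with $\chi_*(n\delta)=\zeta^n\Psi(\phi_*)$.

By \eqref{Coh1}, the vectors $\zeta^n\Psi(\phi^{(n)})$ are the values at the times $n\delta$ of a solution $\chi$ of \eqref{Imp}. Moreover,
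\[
\|\Psi(\phi^{(n)})-\Psi(\phi_*)\|_{\ell^2}\le C|\gamma_n-\gamma_*|\to0\qquad(n\to-\infty).
\]
Thus $\chi$ is the solution from Lemma \ref{Scat}. But $\phi^{(0)}=\phi_*$ gives $w(0)=0$, a contradiction.

Hence $T_\theta$ has spectral radius less than one for every real $\theta$. By compactness, $\|T_\theta^n\|\le C\rho^n$ in a complex neighbourhood of $T^d$. The operators $g\mapsto\cL^n(V_n(0,j)\,g\circ\sigma_j)$ are the Fourier coefficients of $\theta\mapsto T_\theta^n$, and the claim follows by shifting the contour.
\end{proof}

\paragraph{Leading order reduction}

\begin{theorem}\label{Gap}
For $p\in T^d\setminus\{0\}$, the spectral radius of $\cT_p$ is less than one. The operator $\cT_0$ has the algebraically simple eigenvalue $1$, and the rest of its spectrum lies in a disc of radius less than one.
\end{theorem}

\begin{proof}
\emph{Step 1: distant indices.} We claim that there is $\rho_1<1$ such that, for each $n$ and a suitable $R_n$,
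\begin{equation}\label{Far}
|\cT_p^nc|\le C\rho_1^n\|c\|+C_n\sum_{|r|\le R_n}|c_r|_\infty .
\end{equation}
The norms are sums over components, and $|\cT_p^nc|\le C_n|c|$. It therefore suffices to consider kernels with a single component $c_{r'}$ of norm at most one, and to let $|r'|\to\infty$. By \eqref{Iter},
\[
|\cT_p^nc|\le\sum_{j,h}I_{j,h},\qquad I_{j,h}=\big|\cL^n\big(V_n(0,j)\,g\,V_n(l+h,l)^*\big)\big|_\infty ,
\]
where $l=j+r'$ and $g=c_{r'}\circ\sigma_j$. We have $I_{j,h}\le C_n\e^{-\kappa_0(|j|+|h|)}$.

Fix $j$ and $h$, and let $G$ be the ball of radius $|r'|/2$ around $j$. By \eqref{Vlip}, the dependence of $V_n(l+h,l)$ on the phases in $G$ tends to zero as $|r'|\to\infty$. So does the dependence of $V_n(0,j)$ on the phases outside $G$. In $\cL^n$ we first average over the phases in $G$, keeping the others frozen. Since $\dist(s,\{j,l\})=|s-j|$ for $s\in G$, the frozen function $g$ has norm at most one in $B_{\{j\}}$. Lemma \ref{Amp}, applied to its columns, and \eqref{Vdec} give
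\[
\limsup_{|r'|\to\infty}\ \sup_gI_{j,h}\le C\rho^n\e^{-\eta|j|}\,\e^{c_1\kappa'n}\e^{-\kappa'|h|}
\]
for every $\kappa'\in(0,\kappa_0]$. Choose $\kappa'$ with $\rho_1=\rho\,\e^{c_1\kappa'}<1$. Dominated convergence in $(j,h)$ proves \eqref{Far}.

\emph{Step 2: essential spectrum.} By \eqref{LYeq} there is $n_0$ with $[\cT_p^{n_0}c]\le\frac12[c]+K|c|$. Iteration gives
\[
\|\cT_p^{kn_0}c\|\le2^{-k}\|c\|+K'\sum_{i=0}^k2^{i-k}\,|\cT_p^{in_0}c| .
\]
We insert \eqref{Far}. For large $k$, the coefficient of $\|c\|$ is less than $\frac12$. The other terms involve only the supremum norms of finitely many components, and for this seminorm the unit ball is totally bounded. Thus the essential spectral radius of $\cT_p$ is less than one.

\emph{Step 3: peripheral eigenvalues.} Let $c$ be an eigenvector with $|\zeta|\ge1$. The convolution $c_*=c(\phi_*)$ is non-zero by \eqref{Uniq}, and its symbol is continuous. Evaluating \eqref{Coh2} at $\phi_*$ gives
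\[
\big(\e^{\iu\delta(\nu_a(\theta+p)-\nu_{a'}(\theta))}-\zeta\big)\,E_a(\theta+p)\,\hat c_*(\theta)\,E_{a'}(\theta)=0 .
\]
By Assumption \ref{A2}(3) and analyticity, the first factor is non-zero almost everywhere unless $p=0$, $a=a'$ and $\zeta=1$. Hence $p=0$, $\zeta=1$ and $\hat c_*=\sum_am_aE_a$ with scalar functions $m_a$.

Fix $\theta$ and $a$. Let $\chi=\chi_*+w$ be the solution from Lemma \ref{Scat} with $z$ in the range of $E_a(\theta)$, so that $c_*\chi_*=m_a(\theta)\chi_*$. By \eqref{Coh2}, the vectors
\[
\big(c(\phi^{(n)})-m_a(\theta)\big)\chi(n\delta)=\big(c(\phi^{(n)})-c_*\big)\chi(n\delta)+\big(c_*-m_a(\theta)\big)w(n\delta)
\]
are again the values of a solution of \eqref{Imp}. They tend to zero in $\ell^2$ as $n\to-\infty$. Indeed, $\chi$ is bounded in $\ell^\infty$, and the entries of $c(\phi^{(n)})-c_*$ have absolute sum at most $C[c]\,|\gamma_n-\gamma_*|$. By unitarity these vectors vanish for all $n$.

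For $n=0$ we obtain $(c_*-m_a(\theta))w(0)=0$. Lemma \ref{Scat} then shows that $m_{a'}(\theta')=m_a(\theta)$ for all $a'$ and almost all $\theta'$. So $c_*$ is a multiple of $\Id$, and by \eqref{Uniq} so is $c$. There is no Jordan block, since $\cE\circ\cT_0=\cE$ and $\cE(\Id)=1$.
\end{proof}

\paragraph{Elimination of the microstructure}
For an operator $A$ on $\cX$, let $A(r,r'):B_{\{0,r'\}}\to B_{\{0,r\}}$ denote its blocks.

\begin{theorem}\label{Red}
There are $D,p_0,\eta>0$ and $\rho<1$ such that, for complex $p$ with $|p|\le p_0$,
\[
\cT_p^n=\lambda(p)^n\Pi_p+R_{p,n},\qquad\lambda(p)=1-\delta D|p|^2+O(|p|^4),
\]
where in the expansion of $\lambda$ the vector $p$ is real. All terms are analytic in $p$, we have $\Pi_0c=\cE(c)\Id$, and
\begin{equation}\label{Blocks}
\begin{aligned}
\|R_{p,n}(r,r')\|&\le C\rho^n\e^{-\eta|r-r'|},\\
\|(\Pi_p-\Pi_0)(r,r')\|&\le C|p|\,\e^{-\eta(|r|+|r'|)}.
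\end{aligned}
\end{equation}
For $p\in T^d$ with $|p|>p_0$, the first bound in \eqref{Blocks} holds for $R_{p,n}:=\cT_p^n$.
\end{theorem}

\begin{proof}
We use the argument of Combes and Thomas \cite{CT73}. By \eqref{Basic}, the blocks $\e^{\xi\cdot(r-r')}\cT_p(r,r')$ define a bounded operator $\cT_{p,\xi}$ that is analytic in $p$ and in small $\xi\in\C^d$. Theorem \ref{Gap} and analytic perturbation theory \cite[Ch.~VII]{Kat66} decompose $\cT_{p,\xi}^n$ near $(p,\xi)=0$ into a rank-one part and a remainder of norm at most $C\rho^n$.

For imaginary $\xi$, the operator $\cT_{p,\xi}$ is isometrically conjugate to $\cT_p$. By analyticity, the eigenvalue is independent of $\xi$, and the blocks of both parts are those for $\xi=0$ multiplied by $\e^{\xi\cdot(r-r')}$. Taking $\xi$ real and parallel to $r-r'$ gives the bound for $R_{p,n}$, and also $\|\Pi_p(r,r')\|\le C\e^{-\eta|r-r'|}$. Since $\Pi_p$ has rank one and is close to $\Pi_0$,
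\[
\|\Pi_p(r,r')\|\le C\,\|\Pi_p(r,0)\|\,\|\Pi_p(0,r')\| .
\]
The Schwarz lemma now yields the second bound in \eqref{Blocks}. For $|p|>p_0$ we argue in the same way, using Theorem \ref{Gap} and compactness.

By Assumption \ref{A2}(1), $\lambda$ is invariant under permutations and sign changes of the coordinates. This gives the expansion with some $D\in\C$. Taking adjoints of kernels shows that $\lambda(-p)=\overline{\lambda(p)}$ for real $p$, so $D$ is real.

It remains to prove $D>0$. Let $c(p)$ be an analytic eigenvector with $c(0)=\Id$, and set
\[
Y(p)=U_p\,c(p)\,U^*-\lambda(p)\,c(p)\circ f .
\]
By \eqref{Pyth} we have $\|Y(p)\|_2^2=(1-|\lambda(p)|^2)\|c(p)\|_2^2$ for real $p$, and hence
\[
2\delta D=\|\partial_{p_1}Y(0)\|_2^2 .
\]
If $D=0$, the continuous kernel $\partial_{p_1}Y(0)$ vanishes at $\phi_*$. With $\hat g$ the symbol of $\partial_{p_1}c(0)$ at $\phi_*$, this means
\[
(\partial_{\theta_1}\hat U_*)\hat U_*^*+\hat U_*\hat g\hat U_*^*-\hat g=0 .
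\]
We multiply by $E_a$ and take the trace, and find $\iu\delta\,\partial_{\theta_1}\nu_a=0$. By symmetry $\nu_a$ is then constant, a contradiction.
\end{proof}

After decreasing $p_0$, we may assume that $|\lambda(p)|\le\e^{-\delta D|p|^2/2}$ for real $p$ with $|p|\le p_0$.

\subsection{Justification of the reduced model}

By density we may assume that $\psi^0$ is finitely supported. We write $t=n\delta+t'$ with $0\le t'<\delta$. The propagator $V(t')$ of an incomplete step obeys the same bounds as $U$. By \eqref{Basic}, the kernel $U_pU^*-\Id$ has components of norm at most $C|p|\e^{-\eta|r|}$, after decreasing $\eta$ if necessary. The same holds for an incomplete step.

\paragraph{Convergence in the mean}

\begin{proof}[Proof of Theorem \ref{AbsThm}(1) and (2)]
Both bounds are trivial for $|p|>p_0$. For $|p|\le p_0$ we have
\[
|\lambda(p)^n-\e^{-D|p|^2t}|\le C|p|^2,\qquad N\cE(c^p)=\langle\psi^0,\e^{-\iu p\cdot X}\psi^0\rangle .
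\]
Since $|c^p_r|\le1$, Theorem \ref{Red} shows that each component of $\cT_p^nc^p$ differs from that of $\lambda(p)^n\cE(c^p)\Id$ by at most $C(|p|+\rho^n)$. This remains true after the incomplete step. Inserting this into \eqref{Mean} and replacing $p$ by $-p$ proves (2).

For (1) we take for $Q$ the projection onto the site $0$, so that the right hand side of \eqref{Mean} is $N\cE(\cT_p^nc^p)$. For fixed $c$ with $\sup_r|c_r|\le1$ and no dependence on $\phi$, the function $q\mapsto\cE(R_{q,n}c)$ is analytic, uniformly bounded, and zero at $q=0$. It is therefore $O(|q|)$, which removes the term $\rho^n$. The incomplete step contributes $O(|p|)$, because $\|H\e^{\iu p\cdot X}-\e^{\iu p\cdot X}H\|\le C|p|$.
\end{proof}

\paragraph{Self-averaging}
We use the Efron--Stein inequality \cite{ES81}. For a square-integrable function $F$ of independent variables it states that $\Var F\le\frac12\sum_s\E|\nabla_sF|^2$. Here $\nabla_sF$ is the change of $F$ when the $s$-th variable is replaced by an independent copy.

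\begin{proof}[Proof of Theorem \ref{AbsThm}(3)]
Let $\|\Phi\|=1$, $F=\langle\psi(t),\Phi\psi(t)\rangle$ and $\phi^m=f^m\phi$. For $m\le n$ we have
\[
F=\langle\psi(m\delta),\Phi_m\psi(m\delta)\rangle ,
\]
where $\Phi_m$ is $\Phi$ transported backwards from time $t$ to time $m\delta$. It has norm one and depends only on $\phi^m$. We fix an integer $M\geq1$ and first assume $n\ge M$. The functions
\[
F_m=\E[F\,|\,\phi^m]=\Tr(\Phi_m\Gamma_m)(\phi^m)
\]
form a reversed martingale, so
\begin{equation}\label{Split}
\Var F=\E\Var(F\,|\,\phi^M)+\sum_{m=M}^{n-1}\E\Var(F_m\,|\,\phi^{m+1})+\Var F_n .
\end{equation}

\emph{Early times.} Given $\phi^M$, the coordinates of $\phi$ are independent. Put $a_s=\sum_l\e^{-\kappa_0|s-l|}|\psi^0_l|$. By \eqref{Vlip}, resampling $\phi_s$ changes $(V_M\psi^0)_j$ by at most $C_M\e^{-\kappa_0|j-s|}a_s$. Hence
\[
|\nabla_sF|\le C_M\,a_s\Big(a_s+\sum_j\e^{-\kappa_0|j-s|}\,|(\Phi_MV_M\psi^0)_j|\Big).
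\]
The bracket is bounded in $\ell^2$ as a function of $s$, and $a_s\le C\|\psi^0\|_{\ell^\infty}$. The first term in \eqref{Split} is thus at most $C_M\|\psi^0\|_{\ell^\infty}^2$. If $n<M$, the same computation without conditioning gives this bound for $\Var F$ itself.

\emph{Late times.} For $M\le m<n$ we have $F_m=\Tr(\Phi_{m+1}A)$, where $A=(U\Gamma_mU^*)(\phi^m)$. Given $\phi^{m+1}$, the coordinates of $\phi^m$ are independent and $\Phi_{m+1}$ is fixed. The rows and columns of $\Phi_{m+1}$ have $\ell^2$ norm at most $C$. The Cauchy--Schwarz inequality with weight $\e^{\kappa\dist(s,\{j,l\})}$ therefore gives
\[
|\nabla_sF_m|^2\le C\sum_{j,l}\e^{\kappa\dist(s,\{j,l\})}\,|\nabla_sA(j,l)|^2 .
\]
By \eqref{Bloch}, $A=\int\e^{\iu p\cdot X}a^p\,\d p$ with the covariant kernels $a^p=U_p(\cT_p^mc^p)U^*$. The joint law of the phases and their resampled copies is translation invariant. So $\nabla_sA(s+j,s+l)$ has the same law as $\int\e^{\iu p\cdot(s+j)}\nabla_0a^p(j,l)\,\d p$, and Plancherel's theorem in $s$ yields
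\[
\sum_s\E|\nabla_sA(s+j,s+l)|^2\le C\e^{-2\kappa\dist(0,\{j,l\})}\int[a^p_{l-j}]^2\,\d p .
\]
Summing over $j$ and $l$, we obtain
\[
\E\Var(F_m\,|\,\phi^{m+1})\le C\int\sum_r[a^p_r]^2\,\d p .
\]

The kernel $\Id$ does not depend on the phases, so it does not contribute to these seminorms. Theorem \ref{Red} and the bound for $U_pU^*-\Id$ give, with a possibly smaller $\eta$,
\[
[a^p_r]\le C|p|\,\e^{-\delta D|p|^2m/2}\,\e^{-\eta|r|}\,\mathbf 1_{|p|\le p_0}+C\rho^m\sum_{r'}\e^{-\eta|r-r'|}|c^p_{r'}| .
\]
By Young's inequality and Lemma \ref{Trafo},
\[
\int\sum_r[a_r^p]^2\,\d p\le Cm^{-1-d/2}.
\]
The term $\Var F_n$ obeys the same bound with $m=n$. To see this, take $A=(V(t')\Gamma_nV(t')^*)(\phi^n)$ and resample the coordinates of $\phi^n$ without conditioning.

Altogether,
\[
\Var F\le C_M\|\psi^0\|^2_{\ell^\infty}+CM^{-d/2}
\]
for all $t$ and $M$. We take for $\omega$ the infimum of the right hand side over $M$.
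\end{proof}

\section{Two-scale reductions for the atomic chain}\label{Chain}

\subsection{From KG to the heat equation}

Let $\Omega=(v-\alpha\triangle)^{1/2}$. Its symbol satisfies
\[
\Omega^2(\theta)=v+2\alpha\sum_{i=1}^d(1-\cos\theta_i).
\]
Since $v>0$, both $\Omega$ and $\Omega^{-1}$ have exponentially decaying kernels. The variable $\psi=(\Omega x,\dot x)/\sqrt2$ satisfies $\|\psi\|^2=\mathcal H$, and \eqref{KG} takes the form \eqref{Abs} with
\[
N=2,\qquad H=\begin{pmatrix}0&-\iu\Omega\\\iu\Omega&0\end{pmatrix},\qquad u=\begin{pmatrix}0\\1\end{pmatrix}.
\]

\begin{lemma}\label{Check}
These data satisfy Assumption \ref{A2}.
\end{lemma}

\begin{proof}
Condition (1) is clear. The eigenvalues of $\hat H+\beta uu^*$ are $\frac12(\beta\pm S)$ with $S=(\beta^2+4\Omega^2)^{1/2}>0$. The vector $(1,0)$ is not an eigenvector, so (2) holds.

For (3), suppose first that $S(\theta+p)-S(\theta)$ is constant. Its mean is zero, so $\Omega^2$ is $p$-periodic. As $\Omega^2$ has a unique minimum on $T^d$, we get $p=0$. Suppose next that $S(\theta+p)+S(\theta)=K$ is constant. Then
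\[
S(\theta+p)-S(\theta)=\big(S^2(\theta+p)-S^2(\theta)\big)/K ,
\]
so $S$ is a trigonometric polynomial in $\theta_1$. Its square has even degree, whereas $\beta^2+4\Omega^2$ has degree one. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
A Hermitian form in finitely many of the $x_l,\dot x_l$ is a local observable in the sense of \S\ref{Gen}. The Gibbs state with unit energy per site has covariance $\frac12\Id$ in the variable $\psi$, and hence $\overline Q=\frac12\Tr Q$. The kernels of the local energies sum to $\Id$, so Schur's test gives
\begin{equation}\label{Comp}
\Big|\sum_j\e^{\iu p\cdot j}e_j-\langle\psi,\e^{\iu p\cdot X}\psi\rangle\Big|\le C|p|\,\mathcal H .
\end{equation}
Part (1) follows from \eqref{Comp} and Theorem \ref{AbsThm}(1).

In part (2) the total energies are bounded. We apply Theorem \ref{AbsThm}(2) and \eqref{Comp} with $p=\eps k$ and $t=\tau/\eps^2$, and obtain
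\[
\E\sum_j\e^{\iu k\cdot\eps j}Q_j(\tau/\eps^2)\;\longrightarrow\;\overline Q\,\e^{-D|k|^2\tau}\int\e^{\iu k\cdot y}\,E_0(\d y).
\]
By dominated convergence, the claimed limit holds in the mean whenever $g$ has an integrable Fourier transform. The operator $\Phi=\sum_jg(\eps j)Q_j$ has norm at most $C_Q\|g\|_\infty$, so the limit extends to all $g\in C_0(\R^d)$. Finally, $\|\psi^0\|^2_{\ell^\infty}\le C\sup_je_j(0)\to0$. For real $g$, which suffices, the variance tends to zero by Theorem \ref{AbsThm}(3).
\end{proof}

\subsection{From the Schr\"odinger lattice to the heat equation}

Equation \eqref{Sch} is the case $N=1$, $H=\triangle$ of \eqref{Abs}, and Assumption \ref{A2} is immediate. The preceding proof thus gives Theorem \ref{Main} for \eqref{Sch}, with $|A_j|^2$ in place of $e_j$ and $\Tr Q$ in place of $\overline Q$.

\begin{remark}
It is asked in \cite{GHM08} whether reduced models inherit the Hamiltonian structure of the lattice. Here the microscopic system is Hamiltonian, although not autonomous, and the macroscopic density of its Noether integral evolves irreversibly.
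\end{remark}

\subsection{Outlook to further examples}

Three questions are left open. First, for data concentrated on finitely many atoms we obtain the heat equation only in the mean. A law of large numbers would require information on quartic observables. Second, for the unpinned chain with $v=0$ the kernel of $\Omega$ decays only algebraically, and our function spaces do not apply. Third, anharmonic forces destroy the closed equation for $\Gamma_n$, and so does any reaction of the lattice on the phases. Treating these effects would be the next step towards Fourier's law for a closed Hamiltonian lattice.

\end{document}
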